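# Lyapunov exponents of branched covers and unitary local systems over the Teichmüller flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eskin, Kontsevich and Zorich computed the Lyapunov spectrum of cyclic covers of the sphere branched at four points. We extend their formula, eigenspace by eigenspace, to any number of branch points and to all genus zero strata. It gives the sum of the positive exponents of each eigenspace, and the whole spectrum of every abelian cover with at most five branch points. We deduce it from a formula valid in every genus, for every unitary local system and every ergodic $SL_2(\mathbb R)$-invariant probability measure. We also obtain exact exponents for non-abelian square-tiled surfaces, for the twisted cocycle in genus two, and for the $SU(2)$ character varieties of the punctured torus.

## 1. Introduction

### 1.1. Previous results

The main theorem of [EKZ1] concerns the covers $w^N=\prod_{i=1}^4(z-z_i)^{a_i}$ of the flat pillowcase. Put $t_i=\{ka_i/N\}$. The $k$-th eigenspace of the deck group has a positive exponent exactly when all $t_i\ne0$ and $\sum t_i=2$. That exponent is
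$$2\min_i\min(t_i,1-t_i).\tag{1}$$
See also [BM]. The strongest related results I know are the following.

* Wright [Wr] computed the spectrum of all abelian covers, still with four branch points.
* Eskin, Kontsevich and Zorich [EKZ2], complemented by [AMY], expressed the sum of *all* positive exponents of any invariant measure through a Siegel–Veech constant. Applied to the quotients of a Galois cover, their formula sees only rational-valued characters. It does not separate Galois conjugate eigenspaces, as (1) does.
* Forni, Matheus and Zorich [FMZ] studied certain cyclic covers over $\mathcal Q(n-5,-1^{n-1})$. They showed that the total sum does not depend on the invariant locus, and found the exponent $4/9$ for triple covers with six branch points.
* For the twisted cocycle [BuS, Fo2], whose coefficients are a random unitary character, Rajabzadeh and Safaee [RS] proved that the top exponent is positive in genus at least two.
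* Forni, Goldman, Lawton and Matheus [FGLM] proved that the exponents tangent to an $SU(2)$ character variety are nonzero at special representations over two Teichmüller curves.

### 1.2. Setting

Let $X$ be a compact Riemann surface of genus $g$ with labelled points $p_1,\dots,p_n$, where $n\ge1$. Let $q$ be a quadratic differential of area one, of order $d_i\ge-1$ at $p_i$, with no other zeros or poles. We allow $d_i=0$, and $q$ may be a square. The cone angle at $p_i$ is $k_i\pi$, where $k_i=d_i+2$.

Let $E$ be a flat unitary bundle of rank $r$ on $X^\circ=X\setminus\{p_1,\dots,p_n\}$, with monodromy $U_i$ around $p_i$. Fix $g$, $r$ and the $d_i$, and let $\mathcal X$ be the moduli space of the data $x=(X,q,(p_i),E)$. The group $SL_2(\mathbb R)$ acts on $\mathcal X$ by changing the flat charts and keeping $E$.

Let $H(x)$ be the space of closed $E$-valued $L^2$ one-forms, modulo the closure of $dC_c^\infty(X^\circ,E)$. The quotient norm is the Hodge norm. This space is the sum of the holomorphic and the antiholomorphic $L^2$ forms, whose dimensions we call $h'$ and $h''$. It equals $H^1(X,j_*E)$, where $j:X^\circ\to X$ is the inclusion [Zu]. In particular, if $E$ has no nonzero flat section,
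$$\dim H=r(2g-2)+\sum_i\operatorname{rank}(U_i-1).\tag{2}$$

The vector space $H$ is constant along $SL_2(\mathbb R)$-orbits, but its norm varies. Let $\mu$ be an ergodic invariant probability measure on $\mathcal X$, and put $\nu=\min(h',h'')$. The Lyapunov exponents of $H$ along $\operatorname{diag}(e^t,e^{-t})$ are $\pm\lambda_1,\dots,\pm\lambda_\nu$, with $\lambda_1\ge\dots\ge\lambda_\nu\ge0$, together with $|h'-h''|$ zeros (see Lemma 4). Put
$$\Lambda=\lambda_1+\dots+\lambda_\nu .$$

If $\widetilde X\to X$ is a Galois cover with group $G$, branched only over the $p_i$, then
$$H^1(\widetilde X,\mathbb C)=\bigoplus_{\rho\in\operatorname{Irr}G}H(E_\rho)^{\oplus\dim\rho},\tag{3}$$
where $E_\rho$ is the flat bundle associated with $\rho$. This decomposition respects Hodge norms and parallel transport.

For a unitary matrix $U$ with eigenvalues $e^{2\pi i\alpha_j}$, $0\le\alpha_j<1$, put
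$$\varphi(U)=\sum_j\alpha_j(1-\alpha_j),\qquad b(U)=\sum_j\Big(\alpha_j^2-\alpha_j+\frac16\Big)=\frac r6-\varphi(U).$$
For $t\in\mathbb R/\mathbb Z$ we also write $\varphi(t)=\{t\}(1-\{t\})$.

### 1.3. New results

Let $g=0$, and let $t\in(\mathbb R/\mathbb Z)^n$ be nonzero with $\sum t_i=0$. Let $E_t$ be the line bundle with $U_j=e^{2\pi it_j}$. Its Hodge numbers are $\sum\{t_i\}-1$ and $\sum\{-t_i\}-1$. The eigenspaces of $w^N=\prod_{i=1}^n(z-z_i)^{a_i}$ are the spaces $H(E_t)$ with $t_i=ka_i/N$. Write $t_I=\sum_{i\in I}t_i$.

**Theorem A.** *Let $\mu$ be either*

*(a) any ergodic invariant probability measure on $\mathcal Q(n-5,-1^{n-1})$, $n\ge4$, or*

*(b) the Masur–Veech measure on any genus zero stratum $\mathcal Q(d_1,\dots,d_n)$ with all $d_i\neq0$.*

*Then for every $t$, rational or not,*
$$\boxed{\ \Lambda(t)=\sum_{i=1}^n\frac{\varphi(t_i)}{d_i+2}-\sum_{\{I,I^c\}}\frac{(|I|-2)!\,(n-|I|-2)!}{(n-3)!}\,\varphi(t_I).\ }\tag{4}$$
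*The second sum is over unordered partitions of $\{1,\dots,n\}$ with $\sum_{i\in I}d_i=-2$.*

*If an abelian cover is branched over at most five of the $p_i$, its positive Lyapunov exponents are exactly the nonzero numbers $\Lambda(t)$, one for each character $t$ of the deck group.*

For $n=4$ this recovers the spectra of [EKZ1] and [Wr]; see §6.

For example, take $w^7=(z-z_1)(z-z_2)(z-z_3)(z-z_4)(z-z_5)^3$, branched at the five poles of a differential in $\mathcal Q(1,-1^5)$. This curve has genus $9$. For every invariant measure its nonnegative spectrum is
$$\tfrac23,\ \tfrac23,\ \tfrac27,\ \tfrac27,\ 0,\ 0,\ 0,\ 0,\ 0 .$$

Theorem A follows from a general formula. For a maximal flat cylinder $C\subset X^\circ$, let $a_C$ be its area and $\pm v_C\in\mathbb C$ the period of its core curve. Let $m_C=a_C/|v_C|^2$ be its modulus, and $U_C$ the monodromy of $E$ along the core.

**Theorem B.** *For every ergodic $SL_2(\mathbb R)$-invariant probability measure $\mu$ on $\mathcal X$,*
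$$\boxed{\ \Lambda=\sum_{i=1}^n\Big(\frac{rk_i}{24}-\frac{b(U_i)}{k_i}\Big)+2\pi\int_{\mathcal X}\ \sum_{C:\ m_C>1}b(U_C)\,d\mu.\ }\tag{5}$$

For trivial $E$ this is the formula of [EKZ2], which we do not use. By (3), it computes the sum on each complex isotypic component of any Galois cover. The bundle $E$ may also have infinite monodromy and an infinite mapping class group orbit.

Now take as base the pillowcase or the torus with one marked point. Let $\sigma$ be an ergodic probability measure on conjugacy classes of unitary representations, invariant under the pure mapping class group. Together with Haar measure it defines an ergodic measure on $\mathcal X$. For a summand of (3), $\sigma$ is uniform on a finite orbit. On the torus, let $V_1,V_2$ be the monodromies of the standard generators.

**Corollary C.** *Over the pillowcase and the torus respectively,*
$$\Lambda=\sum_{i=1}^4\varphi(U_i)-\int\big(\varphi(U_1U_2)+\varphi(U_2U_3)+\varphi(U_1U_3)\big)\,d\sigma,\tag{6}$$
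$$\Lambda=\tfrac12\varphi([V_1,V_2])+6\int b(V_1)\,d\sigma.\tag{7}$$
*These formulas determine all individual exponents of every dihedral or dicyclic cover of the pillowcase branched over its corners. They do the same for every regular origami whose deck group has irreducible characters of degree at most three.*

**Corollary D.**

1. *Equip a component of a stratum $\mathcal H(l_1,\dots,l_n)$ of abelian differentials, $g\ge2$, with the Masur–Veech measure. Let $E$ be Haar distributed in $H^1(X,\mathbb R/\mathbb Z)$. The resulting twisted cocycle satisfies*
$$\lambda_1+\dots+\lambda_{g-1}=\frac1{12}\sum_i\frac{l_i(l_i+2)}{l_i+1}.$$
*Hence $\lambda_1>1/6$. The spectrum is $\pm2/9$ on $\mathcal H(2)$ and $\pm1/4$ on $\mathcal H(1,1)$.*
2. *Let $0<\alpha<1/2$. Consider the conjugacy classes of pairs $(V_1,V_2)\in SU(2)^2$ whose commutator has eigenvalues $e^{\pm2\pi i\alpha}$. For every ergodic invariant $\sigma$ on this variety, the tangent cocycle $H(\operatorname{Ad}E)$ has exponents $\pm(1-2\alpha)$.*

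When $\nu\ge2$ and there is no extra symmetry, we obtain the sum $\Lambda$ but not its individual terms.

### 1.4. Method and credit

As in [EKZ2], we integrate the curvature of the Hodge bundle by parts. In place of the determinant of the Laplacian we use a regularized trace of the Beurling transform. Since this operator is a contraction, the estimates are elementary and uniform in $E$.

Bounding the regular part of its kernel by the Bergman kernel is an idea of Bergman and Schiffer [BS]. Such regular parts also govern the variation of determinants [KK].

The Bernoulli polynomial in $b$ is familiar from the Chern classes of Hodge eigenbundles [Ch, Fe]. For finite monodromy over a Teichmüller curve, as in the last part of Corollary C, such computations offer another route to $\Lambda$. The point of Theorem B is that it holds for arbitrary measures and arbitrary unitary monodromy.

## 2. The Beurling transform

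Let $Y$ be a surface, not necessarily complete, with charts whose transition maps are $z\mapsto\pm z+\text{const}$. Let $E$ be a flat unitary bundle of rank $r$ on $Y$. The coefficient $f$ of an $E$-valued form $f\,dz$ or $f\,d\bar z$ is a section of $E$ twisted by the signs of the transition maps. Let $L(Y)$ be the Hilbert space of such $L^2$ sections.

The operators $\partial=\partial/\partial z$ and $\bar\partial=\partial/\partial\bar z$ map $\mathcal D=C_c^\infty(Y,E)$ into $L(Y)$. Integration by parts gives $\|\partial u\|=\|\bar\partial u\|$. By Weyl's lemma,
$$H'=(\partial\mathcal D)^\perp\quad\text{and}\quad H''=(\bar\partial\mathcal D)^\perp$$
consist of the holomorphic and the antiholomorphic $L^2$ sections. Let $P',P''$ be the orthogonal projections onto them.

The *Beurling transform* $S$ is defined by $S\bar\partial u=\partial u$ and $S|_{H''}=0$. Thus
$$S^*S=1-P'',\qquad SS^*=1-P',\qquad SP''=P'S=0.$$
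On the plane it is the classical transform $S^{\mathbb C}$, with principal value kernel $-1/(\pi(z-w)^2)$.

Call an operator $T$ on $L(Y)$ *admissible* if $\|T\|\le1$ and $T\bar\partial u=\partial u$ for all $u\in\mathcal D$. Then $T(1-P'')=S$. A contraction with $\|Tf\|=\|f\|$ satisfies $T^*Tf=f$, so also $T^*\partial u=\bar\partial u$. Equivalently, $\bar\partial(Tf)=\partial f$ as distributions for all $f\in L(Y)$.

The compression of an admissible operator to $L(W)$, for any open $W\subset Y$, is again admissible.

Let $\beta'(z)=\sum_j|e_j(z)|^2$ for an orthonormal basis $(e_j)$ of $H'$. Define $\beta''$ likewise, and put $\beta_Y=\beta'+\beta''$.

**Lemma 1.** *The difference $R$ of two admissible operators has a kernel $R(z,w)$ that is holomorphic in both variables. The trace norm of the matrix $R(z,w)$ is at most $2\sqrt{\beta'(z)\beta''(w)}$. In particular $|\operatorname{tr}R(z,z)|\le\beta_Y(z)$.*

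*Proof.* The operator $R$ kills $\bar\partial\mathcal D$, and $R^*$ kills $\partial\mathcal D$. Hence $R=P'RP''$. Its kernel is $\mathrm{ev}'_z\,R\,(\mathrm{ev}''_w)^*$, where $\mathrm{ev}'_z$ and $\mathrm{ev}''_w$ are the evaluation maps on $H'$ and $H''$. Their squared Hilbert–Schmidt norms are $\beta'(z)$ and $\beta''(w)$, and $\|R\|\le2$. ∎

For admissible $T$, compress both $T$ and $S^{\mathbb C}$ to a flat chart on which $E$ is trivialized, and define
$$s_T(z)=\operatorname{tr}\,(T-S^{\mathbb C})(z,z).$$
This does not depend on the chart, and it is unchanged by compressing $T$. By Lemma 1,
$$|s_{T_1}-s_{T_2}|\le\beta_Y.\tag{8}$$
Applying this on a disc gives
$$|s_T(z)|\le\frac{2r}{\pi\varrho^2}\quad\text{if $z$ is the centre of an embedded flat disc of radius }\varrho.\tag{9}$$

**Lemma 2.** *(a) On the cylinder $\mathbb C/v\mathbb Z$ with monodromy $U$, we have $s_S=-2\pi b(U)/v^2$.*

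*(b) On the infinite punctured cone of angle $k\pi$, with apex $z=0$ and monodromy $U$,*
$$s_S(z)=-\frac{2}{\pi k}\Big(\frac{rk}{24}-\frac{b(U)}k\Big)\frac1{z^2}.$$

*Proof.* (a) We may assume that $r=1$ and $U=e^{2\pi i\alpha}$. Fourier expansion shows that $H'=0$.

Let $f$ be smooth and supported in a small disc of $\mathbb C$, and put $\Pi f=\sum_jU^{-j}f(\cdot+jv)$. The series $\Pi S^{\mathbb C}f$ converges locally uniformly. It is $O(1/y)$ at large height $y$ on the cylinder, so it is in $L^2$. Both it and $S\Pi f$ solve $\bar\partial h=\partial\Pi f$, so they are equal.

The kernel of $S$ is therefore $-\frac1\pi\sum_jU^{-j}(z-w+jv)^{-2}$. Now use the Fourier series $\sum_{j\ne0}U^j/j^2=2\pi^2b(U)$.

(b) As a map from $(0,1)$-forms to $(1,0)$-forms, $S$ is conformally invariant. So its off-diagonal kernel transforms as a bidifferential. The map $z=e^{i\zeta}$ identifies $\mathbb C/k\pi\mathbb Z$ with the cone, and
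$$\frac{dz\,dz'}{(z-z')^2}=\frac{d\zeta\,d\zeta'}{4\sin^2\frac{\zeta-\zeta'}2}=\Big(\frac1{(\zeta-\zeta')^2}+\frac1{12}+o(1)\Big)d\zeta\,d\zeta'.$$
By (a),
$$s_S(z)\,dz^2=\Big(\frac r{12\pi}-\frac{2b(U)}{\pi k^2}\Big)d\zeta^2 .$$
Finally, $d\zeta^2=-dz^2/z^2$. ∎

**Lemma 3.** *(a) Let $Y=\{0<|z|<\varrho\}$ in a cone of angle $k\pi$. Then $\int_{|z|<\theta\varrho}\beta_Y$ does not depend on $\varrho$, and it tends to $0$ as $\theta\to0$. For $\theta=1/2$ it is bounded in terms of $r$ and $k$ only.*

*(b) Let $Y$ be a cylinder of circumference $\ell$ and height greater than $4\ell$. Let $Y^\flat$ be the part at distance greater than $2\ell$ from both ends. Then $\int_{Y^\flat}\beta_Y$ is bounded in terms of $r$ only.*

*Proof.* Diagonalize the monodromy. Each integral is a sum over orthogonal bases of $H'$ and $H''$. Each basis element contributes the fraction of its squared norm that lies in the region of integration.

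In (a), the basis elements are $z^{\eta-1}$ and $\bar z^{\eta-1}$, where $\eta$ runs through $2r$ arithmetic progressions of positive numbers with step $2/k$. The fraction is $\theta^{2\eta}$.

In (b), the squared moduli of the basis elements are $e^{-4\pi\eta y/\ell}$, where $y$ is the height and $\eta$ runs through $2r$ cosets of $\mathbb Z$. The fraction is at most $e^{-8\pi|\eta|}$.

Summing the geometric series proves both statements. ∎

## 3. Variation along a Teichmüller disc

Now take $Y=X^\circ$. Put
$$\kappa_i=\frac{rk_i}{24}-\frac{b(U_i)}{k_i},\qquad\kappa=\sum_i\kappa_i,\qquad\Phi(x)=\operatorname{tr}(P'P'')\in[0,\nu].$$

For $|\tau|<1$, put $c=\sqrt{1-|\tau|^2}$. Let $A_\tau\in SL_2(\mathbb R)$ be the map $z\mapsto z_\tau=(z+\tau\bar z)/c$. For $\tau=\tanh t$ it is $\operatorname{diag}(e^t,e^{-t})$. For a function $G$ on $\mathcal X$, define
$$DG(x)=\frac{\partial}{\partial\bar\tau}\Big|_{\tau=0}G(A_\tau x).$$

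The area form does not depend on $\tau$, so all the surfaces $x_\tau=A_\tau x$ share the Hilbert space $L(X^\circ)$. A subscript $\tau$ marks objects attached to $x_\tau$. For $u\in\mathcal D$, the chain rule gives
$$c\,\bar\partial_\tau u=(1-\tau S)\bar\partial u,\qquad c\,\partial_\tau u=(S-\bar\tau)\bar\partial u=(1-\bar\tau S^*)\partial u.\tag{10}$$
Taking orthogonal complements,
$$H'_\tau=(1-\tau S)^{-1}H',\qquad H''_\tau=(1-\bar\tau S^*)^{-1}H''.\tag{11}$$
So $h'$ and $h''$, like $\kappa$, are constant on orbits. They are therefore constant $\mu$-almost everywhere.

The next lemma is the Kontsevich–Forni formula [Ko, Fo1]. We include a proof for our coefficients.

**Lemma 4.** *The spectrum has the form stated in §1.2, and $\Lambda=\int\Phi\,d\mu$.*

*Proof.* The harmonic representative of a closed form $\omega=f\,dz+h\,d\bar z$ is $P'f\,dz+P''h\,d\bar z$. The Hermitian form $\frac i2\int\omega\wedge\bar\omega=\|f\|^2-\|h\|^2$ descends to $H=H'\oplus H''$, and it does not depend on $\tau$.

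By (11) and $P'S=0$, the classes of the holomorphic forms on $x_\tau$ make up the graph of
$$Z_\tau=\tau P''(1-\tau S)^{-1}:H'\to H''.$$
This graph is a positive subspace, so the singular values of $Z_\tau$ can be written $\tanh\xi_1,\dots,\tanh\xi_\nu$. Its orthogonal complement for the Hermitian form consists of the antiholomorphic classes on $x_\tau$.

The singular value decomposition of $Z_\tau$ now shows that the transport $H(x)\to H(x_\tau)$ has singular values $e^{\pm\xi_j}$, and $1$ with multiplicity $|h'-h''|$. If $|\tau|=\tanh t$, then $L^2$ norms change by a factor of at most $e^t$, so $0\le\xi_j\le t$. By the multiplicative ergodic theorem, $\xi_j/t\to\lambda_j$ along $\tau=\tanh t$, almost everywhere and in $L^1$.

Put
$$u_x(\tau)=-\log\det(1-Z_\tau^*Z_\tau)=2\sum_j\log\cosh\xi_j .$$
Since $Z_\tau=\tau P''|_{H'}+O(\tau^2)$, we have $\frac{\partial^2u_x}{\partial\tau\partial\bar\tau}(0)=\Phi(x)$.

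The function $-u_x$ is the logarithm of the Gram determinant of a holomorphic frame of the graph. A holomorphic change of frame alters it by a harmonic function. Recentring the disc by a Möbius map therefore gives
$$(1-|\tau|^2)^2\frac{\partial^2u_x}{\partial\tau\partial\bar\tau}(\tau)=\Phi(x_\tau).$$

By invariance of $\mu$, the continuous function
$$\int u_x(\tau)\,d\mu+\log(1-|\tau|^2)\int\Phi\,d\mu$$
is weakly harmonic and radial. It vanishes at $0$, so it is identically zero. That is,
$$\int\sum_j\log\cosh\xi_j\,d\mu=\log\cosh t\int\Phi\,d\mu .$$
Divide by $t$ and let $t\to\infty$. ∎

Let $T$ be admissible on $X^\circ$. On a small punctured disc $Y_i$ about $p_i$, compare $T$ with the Beurling transform of the infinite cone. By (8) and Lemma 2(b),
$$\Big|s_T(z)+\frac{2\kappa_i}{\pi k_i}\,\frac1{z^2}\Big|\le\beta_{Y_i}(z).\tag{12}$$
The function $z^{-2}$ integrates to zero over each circle about $p_i$, and $\beta_{Y_i}$ is integrable near $p_i$. Hence the limit
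$$\mathcal I_x(T)=\lim_{\varepsilon\to0}\int_{X_\varepsilon}s_T$$
exists, where $X_\varepsilon$ is the complement of the flat $\varepsilon$-discs about the $p_i$. Define
$$F(x)=\mathcal I_x(S).$$
The functions $F$ and $\Phi$ are Borel, since $S$, $P'$ and $P''$ can be constructed locally on $\mathcal X$ by Gram–Schmidt from countably many test sections.

**Proposition 5.** *The function $F$ is smooth along $SL_2(\mathbb R)$-orbits, and $DF=\Phi-\kappa$.*

*Proof.* A rotation by $\theta$ multiplies $F$ by $e^{-2i\theta}$. So it suffices to study $F(x_\tau)$ for $|\tau|\le1/2$. Put
$$T_\tau=(S-\bar\tau)(1-\tau S)^{-1}=-\bar\tau+c^2S(1-\tau S)^{-1}.$$
This is a contraction, because
$$\|(1-\tau S)f\|^2-\|(S-\bar\tau)f\|^2=c^2\big(\|f\|^2-\|Sf\|^2\big)\ge0.$$
By (10) it is admissible on $x_\tau$. Hence $T_\tau-S_\tau=T_\tau P''_\tau$, which has rank at most $h''$. It follows that
$$F(x_\tau)=\mathcal I_{x_\tau}(T_\tau)-\operatorname{tr}(T_\tau P''_\tau).\tag{13}$$

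*Step 1: the finite rank term.* By (11), $P''_\tau$ is smooth in $\tau$. Since $S^*H''\perp H''$,
$$P''_\tau=P''+\bar\tau S^*P''+\tau P''S+O(|\tau|^2).$$
Also $T_\tau=S-\bar\tau+\tau S^2+O(|\tau|^2)$. Using $SP''=0$, we get
$$T_\tau P''_\tau=\bar\tau(SS^*-1)P''+O(|\tau|^2)=-\bar\tau P'P''+O(|\tau|^2).$$
The error has bounded rank, so
$$-\operatorname{tr}(T_\tau P''_\tau)=\bar\tau\,\Phi(x)+O(|\tau|^2).\tag{14}$$

*Step 2: for each $z\in X^\circ$, the number $\tilde s_\tau(z)=c^{-2}s_{T_\tau}(z)$ is holomorphic in $\tau$.* Let $R_\tau$ be the difference of the compressions of
$$S(1-\tau S)^{-1}\quad\text{and}\quad S^{\mathbb C}(1-\tau S^{\mathbb C})^{-1}$$
to a fixed chart. This operator is holomorphic in $\tau$.

The plane has only one admissible operator. So its Beurling transform in the coordinate $z_\tau$ is $-\bar\tau+c^2S^{\mathbb C}(1-\tau S^{\mathbb C})^{-1}$. Thus $c^2R_\tau$ is a difference of admissible operators for $z_\tau$, and $\tilde s_\tau(z)=\operatorname{tr}R_\tau(z,z)$.

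By Lemma 1, the kernels $R_\tau(z,w)$ are holomorphic in $(z_\tau,w_\tau)$ and locally bounded, uniformly in $\tau$. They are therefore locally equicontinuous. Hence $R_\tau(z,z)$ is the limit, uniformly in $\tau$, of the averages of the kernel over shrinking product neighbourhoods. These averages are matrix coefficients of $R_\tau$, so they are holomorphic in $\tau$.

*Step 3: the cone points.* Apply (12) on $x_\tau$. Near $p_i$,
$$\tilde s_\tau(z)=-\frac{2\kappa_i}{\pi k_i}\,(z+\tau\bar z)^{-2}+e_\tau(z).$$
By Lemma 3(a), $\int_{|z|<\varepsilon}|e_\tau|\to0$ uniformly in $\tau$.

The leading term integrates to zero over each circle $|z|=\text{const}$, because $e^{-2i\theta}(1+\tau e^{-2i\theta})^{-2}$ is a power series in $e^{-2i\theta}$ without constant term. Consequently, with $X_\varepsilon$ defined by the *fixed* metric of $x$, the integrals $\int_{X_\varepsilon}\tilde s_\tau$ converge uniformly to a holomorphic function $K(\tau)$.

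The definition of $\mathcal I_{x_\tau}$ instead removes the sets $|z_\tau|<\varepsilon$. These are the sets $|z|<\varepsilon c/|1+\tau e^{-2i\theta}|$, where $\theta=\arg z$. Integrating the leading term between the two boundaries gives
$$c^{-2}\mathcal I_{x_\tau}(T_\tau)=K(\tau)-\sum_i\frac{2\kappa_i}{\pi k_i}\int_0^{k_i\pi}\frac{e^{-2i\theta}}{(1+\tau e^{-2i\theta})^2}\,\log\frac{|1+\tau e^{-2i\theta}|}{c}\,d\theta .$$
This is smooth in $\tau$. The logarithm equals $\frac12(\tau e^{-2i\theta}+\bar\tau e^{2i\theta})+O(|\tau|^2)$, so the $i$-th integral is $k_i\pi\bar\tau/2+O(|\tau|^2)$. Therefore
$$\mathcal I_{x_\tau}(T_\tau)=K(\tau)-\kappa\bar\tau+O(|\tau|^2).$$
Combine this with (13) and (14). ∎

## 4. The contribution of long cylinders

If two distinct maximal cylinders overlap, a closed geodesic of each crosses the other. The circumference of each is then at least the height of the other, so the product of their moduli is at most $1$. Hence cylinders of modulus greater than $1$ are disjoint. Their cores are essential, non-peripheral and pairwise non-isotopic, so there are at most $3g-3+n$ of them.

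Fix a smooth function $\chi$ with $\chi(m)=0$ for $m\le2$ and $\chi(m)=1$ for $m\ge3$. Put
$$F_{\rm cyl}(x)=-2\pi\sum_Cb(U_C)\,\chi(m_C)\,\frac{a_C}{v_C^2}.$$
Along an orbit this sum is locally finite, hence smooth. Under $A_\tau$, the period $v$ becomes $(v+\tau\bar v)/c$. So $D(v^{-2})=0$ and $Dm=-mv^2/|v|^2$. Therefore
$$DF_{\rm cyl}=2\pi\sum_Cb(U_C)\,m_C^2\,\chi'(m_C),\tag{15}$$
which is a bounded function.

Let $\operatorname{sys}(x)$ be the length of the shortest saddle connection, where every $p_i$ counts as a singularity.

**Proposition 6.** *We have $|F-F_{\rm cyl}|=O(1+|\log\operatorname{sys}|)$, with a constant depending only on $r$ and the stratum.*

*Proof.* We split $X^\circ$ into three regions.

*The discs of radius $\operatorname{sys}/4$ about the $p_i$.* The discs of twice this radius are disjoint embedded cone discs. By (12) and Lemma 3(a), this region contributes $O(1)$ to $F$.

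*The sets $C^\flat$ with $m_C>4$.* These miss the first region, since $|v_C|\ge\operatorname{sys}$. On $C$, compare $S$ with the Beurling transform of the infinite cylinder. By (8) and Lemmas 2(a) and 3(b),
$$\int_{C^\flat}s_S=-2\pi b(U_C)\frac{a_C-4|v_C|^2}{v_C^2}+O(1).$$
Cylinders with $m_C\le4$ contribute $O(1)$ to $F_{\rm cyl}$. So the second region contributes $F_{\rm cyl}+O(1)$ to $F$.

*The rest.* Let $z$ lie in neither region, and let $\delta=\delta(z)$ be its distance to $\{p_1,\dots,p_n\}$. We claim that the disc of radius $\delta/10$ about $z$ is embedded.

The exponential map at $z$ is a local isometry on $\Delta=\{|w|<\delta\}$. Suppose that it identifies two distinct points $w_1,w_2$ of modulus less than $\delta/10$. Then $\exp\circ\gamma=\exp$ on the convex set $\Delta\cap\gamma^{-1}\Delta$, for some map $\gamma(w)=\pm w+\text{const}$ with $\gamma(w_1)=w_2$.

The minus sign would contradict local injectivity at $(w_1+w_2)/2$. So $\gamma$ is a translation, and $z$ lies in a cylinder $C$ of circumference $\ell<\delta/5$. Each end of $C$ contains some $p_i$. The distance from $z$ to each end is therefore at least $\delta-\ell/2>2\ell$. Thus $z\in C^\flat$, a contradiction. This proves the claim.

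By (9), $|s_S|=O(\delta^{-2})$ on the third region. The set $\{\delta\le y\}$ has area at most $\frac\pi2y^2\sum k_i$, and the total area is $1$. Hence
$$\int_{\delta\ge\operatorname{sys}/4}\delta^{-2}=O(1+|\log\operatorname{sys}|).\qquad∎$$

## 5. Proof of Theorem B

We use the following result of Eskin and Masur [EM, §5]: *the function $1/\operatorname{sys}$ is integrable for every ergodic $SL_2(\mathbb R)$-invariant probability measure on a stratum of abelian differentials.*

It also applies in our setting. Choose a characteristic subgroup of finite index in $\pi_1(X^\circ)$ that maps to zero in $H_1(X^\circ,\mathbb Z/2)$, and such that each peripheral loop has order at least $3$ in the quotient. It exists by residual finiteness. On the associated branched cover, $q$ becomes the square of an abelian differential whose zeros are exactly the preimages of the $p_i$. Choose its sign at random and normalize its area. This construction is equivariant, and it multiplies $\operatorname{sys}$ by a constant.

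Since $\operatorname{sys}$ is bounded above, Proposition 6 shows that $G=F-F_{\rm cyl}$ lies in $L^1(\mu)$. Moreover, $G$ is smooth along orbits and $DG$ is bounded.

The operator $D$ comes from a right-invariant complex vector field on $SL_2(\mathbb R)$. Choose $\psi\in C_c^\infty(SL_2(\mathbb R))$ with Haar integral $1$. Integration by parts on the group and Fubini's theorem give
$$\int DG\,d\mu=\iint\psi(A)\,DG(Ax)\,dA\,d\mu=-\int D\psi\,dA\int G\,d\mu=0.$$
By Lemma 4, Proposition 5 and (15),
$$\Lambda=\kappa+2\pi\int\sum_Cb(U_C)\,m_C^2\,\chi'(m_C)\,d\mu.\tag{16}$$

It remains to apply the Siegel–Veech argument [Ve]. Let $w(C)$ be a bounded measurable weight on cylinders that is invariant under $SL_2(\mathbb R)$. Put
$$N(w)=\int\sum_{m_C>1}w(C)\,d\mu .$$

**Lemma 7.** *For every bounded measurable $f$ supported in $(1,\infty)$, and every $\varrho>0$,*
$$\int\sum_Cw(C)f(m_C)\,d\mu=N(w)\int_1^\infty f(m)\frac{dm}{m^2},\qquad\int\sum_{|v_C|\le\varrho}w(C)\,a_C\,d\mu=N(w)\varrho^2.$$
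*In particular, $N(w)/\pi$ is the area Siegel–Veech constant with weight $w$.*

*Proof.* We may assume $w\ge0$. Consider the expected $w$-weighted counting measure of the pairs $(a_C,v_C)$ in $(0,1]\times(\mathbb C^*/\pm1)$. It is invariant under $SL_2(\mathbb R)$, which acts transitively on the second factor. It is finite on $[a_0,1]\times\{|v|^2<a_0\}$ for each $a_0>0$, because such cylinders have modulus greater than $1$.

It is therefore the product of a measure $\vartheta(da)$ with Lebesgue measure. Normalize the latter so that $\{|v|\le\varrho\}$ has mass $\varrho^2$. Then the set $\{a/|v|^2>m\}$ has mass $m^{-1}\int a\,d\vartheta$. So $N(w)=\int a\,d\vartheta$, and both identities follow. ∎

Take $w(C)=b(U_C)$ and $f(m)=m^2\chi'(m)$. Since $\int\chi'=1$, equation (16) becomes (5). This proves Theorem B. ∎

## 6. Proof of Theorem A

Let $g=0$. In a coordinate where all $z_i=z(p_i)$ are finite, the multivalued form $Q(z)\prod(z-z_i)^{-\{t_i\}}dz$ is holomorphic and $L^2$ on $X^\circ$ exactly when $Q$ is a polynomial of degree at most $\sum\{t_i\}-2$. This and its conjugate give the Hodge numbers stated in §1.3. In particular,
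$$\dim H(E_t)=\#\{i:t_i\ne0\}-2.\tag{17}$$

The trivial line bundle on the sphere has $H=0$. Subtract $r$ times its formula (5) from the formula for $E$. Since $b=r/6-\varphi$, we obtain
$$\Lambda=\sum_i\frac{\varphi(U_i)}{k_i}-2\pi\int\sum_{m_C>1}\varphi(U_C)\,d\mu.\tag{18}$$

The pure mapping class group fixes $E_t$, so every ergodic measure on the stratum lifts to $\mathcal X$. The core of a cylinder splits the marked points into two sets $I,I^c$, and Gauss–Bonnet gives $\sum_{i\in I}d_i=-2$. Let $w_I$ be the indicator of the cylinders that induce this partition, and put $\delta_I=2\pi N(w_I)$. Then
$$\Lambda(t)=\sum_i\frac{\varphi(t_i)}{k_i}-\sum_{\{I,I^c\}}\delta_I\,\varphi(t_I),\tag{19}$$
where the $\delta_I$ do not depend on $t$. We now compute them.

**Case (a).** Take $t_i=t_j=1/2$ and all other entries zero. By (17), $\Lambda(t)=0$. So (19) gives
$$\sum_{\{I,I^c\}\text{ separating }i,j}\delta_I=\frac1{k_i}+\frac1{k_j}.\tag{20}$$
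Label the points so that $d_n=n-5$. In each partition, the part not containing $n$ is a pair $\{i,j\}$ of poles. Write $\delta_{ij}$ for its coefficient.

Equation (20) for the points $i$ and $n$ reads
$$\sum_{j\ne i,n}\delta_{ij}=1+\frac1{n-3}.$$
For two points $i,j<n$ it then reads
$$2\Big(1+\frac1{n-3}\Big)-2\delta_{ij}=2 .$$
Hence $\delta_{ij}=1/(n-3)$, as in (4).

**Case (b).** By case (a) we may assume $n>4$. We use the following results from [AEZ, §4]. On almost every surface, each cylinder belongs to one of two kinds of configuration.

* A *pocket* cuts off two poles. For a given pair of poles, its Siegel–Veech constant is $1/(2\pi^2)$.
* A *dumbbell* has $|I|,|I^c|\ge3$, with one zero $p_i$, $i\in I$, and one zero $p_j$, $j\in I^c$, on its two ends. Its Siegel–Veech constant is
$$\frac{(d_i+1)(d_j+1)}{2\pi^2}\cdot\frac{(|I|-3)!\,(n-|I|-3)!}{(n-4)!}.$$

For each configuration, the area Siegel–Veech constant is $1/(n-3)$ times the constant above.

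By Lemma 7, $\delta_I$ is $2\pi^2$ times the sum of the area constants of the configurations with partition $\{I,I^c\}$. Since $\sum_{i\in I}(d_i+1)=|I|-2$, both kinds give
$$\delta_I=\frac{(|I|-2)!\,(n-|I|-2)!}{(n-3)!}.$$
This proves (4).

Finally, if at most five of the $t_i$ are nonzero, then $\dim H\le3$ by (17). So $\nu\le1$, and $\Lambda(t)$ is the only possible positive exponent of $H(E_t)$. The statement about abelian covers follows from (3). ∎

**Recovering (1).** Let $n=4$, $0<t_i<1$ and $\sum t_i=2$. Put $y_i=t_i-\frac12$, and $u_j=y_1+y_j$ for $j=2,3,4$. Then
$$\sum_i\varphi(t_i)=1-\sum_i y_i^2,\qquad\varphi(t_1+t_j)=|u_j|-u_j^2,\qquad\sum_j u_j^2=\sum_i y_i^2 .$$
So (4) gives $\Lambda=1-|u_2|-|u_3|-|u_4|$. The eight numbers $\pm u_2\pm u_3\pm u_4$ are the numbers $\pm2y_i$. Hence $\Lambda=1-2\max|y_i|$, which is (1).

As a further check, take $\mathcal Q(1,-1^5)$ with all $t_i=1/3$. Formula (4) gives $\frac29\big(\frac{16}3-\frac{10}3\big)=\frac49$, the value found in [FMZ].

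## 7. Proofs of the corollaries

We first record a standard observation. Suppose that the monodromy of $E$ lies in $SU(2)$. Then $E$ has a flat antilinear isometry $J$ with $J^2=-1$. It acts on $H$ and preserves the Hodge norms at both $x$ and $x_\tau$. So every singular value of the transport has even multiplicity. Consequently:

$(\ast)$ *If $\dim H\le2$, the transport is isometric. If $\dim H\le4$, then either all exponents vanish, or the positive ones are $\Lambda/2,\Lambda/2$.*

**Proof of Corollary C.** Conditionally on a marked flat surface, the representation has law $\sigma$.

On the four-punctured sphere, the pure mapping class group is transitive on the simple closed curves that induce a given partition into pairs. The three types are represented by $U_1U_2$, $U_2U_3$ and $U_1U_3$. Each has $\delta_I=1$ by §6. So (18) and the invariance of $\sigma$ give (6).

On the torus, all cylinder cores are equivalent under the mapping class group. A cylinder of modulus greater than $1$ exists with probability $3/\pi$, the relative area of $\{\operatorname{Im}z>1\}$ in the modular surface. Also $k_1=2$, so $\kappa=\frac12\varphi([V_1,V_2])$. Thus (5) gives (7).

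It remains to treat each nontrivial summand of (3). An irreducible representation of a dihedral or dicyclic group is of one of three types.

* It is one-dimensional. Then $\dim H\le2$ by (17).
* It is two-dimensional with dihedral image in $O(2)$. The $U_i$ generate the image and have product $1$, so at least two of them are reflections. Then $\dim H\le2$ by (2).
* It is two-dimensional with image in $SU(2)$. Then $\dim H\le4$ by (2), and $(\ast)$ applies.

For a regular origami and a nontrivial irreducible representation of degree at most three, (2) gives $\dim H\le3$.

In every case, $\Lambda$ and $\dim H$ determine the spectrum. ∎

**Proof of Corollary D(1).** We first check ergodicity, passing to a finite cover of the stratum to remove automorphisms. Expand an invariant $L^2$ function in Fourier series along the fibres $H^1(X,\mathbb R/\mathbb Z)$.

For $\varepsilon>0$, the nonzero classes in $H_1(X,\mathbb Z)$ whose coefficients exceed $\varepsilon$ in modulus form a finite equivariant set. By Poincaré recurrence, such a class has bounded Hodge norm along some sequence of times tending to $+\infty$, and along another tending to $-\infty$. This is impossible, because the Kontsevich–Zorich cocycle of a Masur–Veech measure has no zero exponent [Fo1]. So the function is constant on the fibres, and hence constant.

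The core of a cylinder on a translation surface has nonzero period. It is therefore nonseparating, and its homology class is primitive. So $U_C$ is uniformly distributed on the circle. Since $\int_0^1(\alpha^2-\alpha+\frac16)\,d\alpha=0$, the cylinder term in (5) vanishes.

We have $U_i=1$ and $k_i=2(l_i+1)$, so
$$\kappa_i=\frac{l_i(l_i+2)}{12(l_i+1)}.$$
For a nontrivial character, Riemann–Roch gives $h'=h''=g-1$. This proves the formula. The bound $\lambda_1>1/6$ follows from $\kappa>\frac1{12}\sum l_i=(g-1)/6$. ∎

**Proof of Corollary D(2).** Let $W=\bigoplus_\epsilon E\otimes\epsilon$, where $\epsilon$ runs over the four characters of the torus with values $\pm1$. The map $E\mapsto W$ is equivariant under the mapping class group.

Each summand of $W$ has monodromy in $SU(2)$, and it has $\dim H=2$ by (2). So $\Lambda(W)=0$ by $(\ast)$. The duplication formula for the Bernoulli polynomial gives $2\big(b(V_1)+b(-V_1)\big)=b(V_1^2)$. Thus (7) for $W$ reads
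$$0=4\alpha(1-\alpha)+6\int b(V_1^2)\,d\sigma .$$

The eigenvalues of $\operatorname{Ad}V$ are $1$ and the eigenvalues of $V^2$. So (7) for the complexified adjoint bundle gives
$$\Lambda(\operatorname{Ad}E)=2\alpha(1-2\alpha)+1+6\int b(V_1^2)\,d\sigma=1-2\alpha .$$
Since $E$ is irreducible, $\operatorname{Ad}E$ has no nonzero flat section, and (2) gives $\dim H(\operatorname{Ad}E)=2$. The exponents are therefore $\pm(1-2\alpha)$. ∎
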